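\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\sK}{\mathscr K}
\newcommand{\bt}{\mathbf t}
\newcommand{\bn}{\mathbf n}
\DeclareMathOperator{\sign}{sign}
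\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\curl}{curl}

\title{On Rayleigh-Taylor mixing up to the Onsager exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We consider two ideal incompressible fluids, initially at rest, with the heavier one lying above a flat interface. We prove that every horizontally averaged motion compatible with the energy inequality is a weak limit of admissible solutions whose velocity is H\"older continuous in space and time with any given exponent $\beta<1/3$, and in which the fluids are separated by a smooth interface at all positive times. This holds in every dimension $n\geq2$, for every density ratio, and in the Boussinesq approximation. The energies converge as well. Hence the action functional which Gebhard, Hirsch and Kolumb\'an derived for subsolutions is the relaxation of the action of such flows. The exponent $1/3$ is optimal for this statement, and above $1/2$ the Boussinesq fluid cannot leave its initial state. The proof combines a corrugation of the interface with a Newton-Nash iteration that is local in space and time.
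\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

A layer of heavy fluid resting on a lighter one is a very unstable equilibrium. In experiments the layers interpenetrate in a turbulent zone whose height grows quadratically in time. Convex integration, brought into fluid dynamics by De Lellis and Sz\'ekelyhidi \cite{DLS}, reproduces such behaviour without any perturbation of the initial state. This was shown for vortex sheets in \cite{SzKH,MSz}, for porous media in \cite{SzIPM}, and for the Rayleigh-Taylor problem in \cite{GKSz,GKBou,GKloc}. One first constructs an averaged motion, called a subsolution, and then finds infinitely many weak solutions oscillating around it.

Two difficulties separate these results from a description of actual mixing layers. The first is the abundance of subsolutions. Maximal energy dissipation has been studied as a selection criterion in \cite{GKBou,GKloc,KO}. Gebhard, Hirsch and Kolumb\'an \cite{GHK} proposed the least action principle instead, and they identified the action of an averaged motion. The second difficulty is the roughness of the solutions. Their velocities are only known to be bounded or square integrable, and the two fluids occupy measurable sets with no interface between them. In contrast, the theories of Kolmogorov and Onsager suggest a velocity with H\"older exponent close to $1/3$, and immiscible fluids are separated by a surface.

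It is therefore natural to ask which averaged motions survive when this regularity is imposed. To our knowledge it was not known whether any solution with continuous velocity leaves the flat state at all. The present article shows that all averaged motions survive.

Let $n\geq2$, $\T=\R/\mathbb Z$ and $\cD=\T^{n-1}\times(-L,L)$. On $(0,T)\times\cD$ we consider
\begin{align}\label{eq:euler}
\begin{split}
\partial_t(\mu v)+\divv(\mu v\otimes v)+\nabla p&=-\rho gAe_n,\qquad \mu=1+a\rho,\\
\divv v&=0,\\
\partial_t\rho+\divv(\rho v)&=0,
\end{split}
\end{align}
together with
\begin{equation}\label{eq:data}
\rho(0,x)=\rho_0(x):=\sign(x_n),\qquad v(0,x)=0,\qquad v_n=0\ \text{ on }\{x_n=\pm L\}.
\end{equation}
Here $\rho\in\{\pm1\}$ marks the heavy and the light fluid, $g>0$ is the gravitational acceleration, $A\in(0,1)$ is the Atwood number and $a\in[0,1)$. The choice $a=A$ gives the inhomogeneous Euler equations. The choice $a=0$ gives the Boussinesq system used in \cite{GHK}. A solution is called admissible if its total energy does not exceed the initial one. Our result reads in short as follows.

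\begin{theorem}\label{thm:intro}
Let $\beta\in(0,1/3)$. Problem \eqref{eq:euler}, \eqref{eq:data} has infinitely many admissible solutions with $v\in\cC^\beta([0,T]\times\overline\cD)$, with continuous pressure, and with a smooth interface between the two fluids for all $t>0$. Their weak limits include the horizontal average of every admissible weak solution, and more generally every admissible one-dimensional subsolution.
\end{theorem}

The precise statement, which includes the convergence of the energies, is Theorem \ref{thm:main}. Its proof has two independent parts. Sections \ref{sec:local} and \ref{sec:stage} concern a homogeneous fluid. They show that a Reynolds stress $R$ can be removed by a $\cC^\beta$ perturbation $w$ obeying the pointwise bound $|w|^2\leq C|R|$. Sections \ref{sec:motions} and \ref{sec:stress} construct approximate solutions with a smooth interface, whose stress is small and vanishes on the interface. The perturbation $w$ then does not move the interface. The two parts are combined in Section \ref{sec:further}, which also treats the least action principle and larger H\"older exponents. Section \ref{sec:summary} lists what remains open.

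Throughout, $\eta\in\cC_c^\infty(-2,2)$ is even, nonincreasing on $[0,\infty)$ and equal to $1$ on $[-1,1]$. A tensor is a field of symmetric matrices, and $v\odot w:=v\otimes w+w\otimes v$.

\section{Averaged motions and their action}\label{sec:profiles}

\subsection{Solutions}
A weak solution is a pair $(\rho,v)$ with $|\rho|=1$ a.e. and $v\in L^2((0,T)\times\cD)$ which satisfies \eqref{eq:euler}, \eqref{eq:data} in the usual distributional sense. We always take $\rho$ weakly continuous in time. Set
\[
E_{kin}(t)=\frac12\int_\cD\mu|v|^2\,dx,\qquad E_{pot}(t)=gA\int_\cD(\rho-\rho_0)x_n\,dx\leq0 .
\]
Admissibility means $E_{kin}+E_{pot}\leq0$ for a.e. $t$.

\begin{definition}
A weak solution is \emph{$\beta$-regular} if $v\in\cC^\beta([0,T]\times\overline\cD)$, if $p\in\cC^0([0,T]\times\overline\cD)$, and if for $t>0$ the sets $\{\rho(t)=1\}$ and $\{\rho(t)=-1\}$ are the upper and the lower side of a smooth, compact, connected hypersurface $\Gamma_t\subset\cD$ which depends smoothly on $t\in(0,T]$.
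\end{definition}

\subsection{Profiles}
For $m\in\R$ and $|r|\leq1$ let
\[
F_a(m,r)=\frac{m^2}{4}\Big(\frac{1+a}{1+r}+\frac{1-a}{1-r}\Big)\in[0,\infty],
\]
with $F_a(0,\pm1)=0$. This function is convex and lower semicontinuous, and $F_a\geq m^2/4$. For $a=0$ it is the degenerate integrand $\frac{m^2}{2(1-r^2)}$ of \cite{GHK}.

\begin{definition}
A \emph{profile} is a pair of measurable functions $(\bar\rho,m)$ of $(t,z)\in(0,T)\times\R$, equal to $(\sign z,0)$ for $|z|\geq L$, such that $|\bar\rho|\leq1$, $F_a(m,\bar\rho)\in L^1$ and
\[
\partial_t\bar\rho+\partial_zm=0,\qquad\bar\rho(0,z)=\sign z
\]
hold weakly. Its energies are
\[
\bar E_{kin}=\int F_a(m,\bar\rho)\,dz,\qquad\bar E_{pot}=gA\int(\bar\rho-\rho_0)z\,dz .
\]
It is \emph{admissible} if $\bar E_{kin}+\bar E_{pot}\leq0$ for a.e. $t$.
\end{definition}

By \cite[Section 2.3]{GHK} the density and the flux of a one-dimensional Boussinesq subsolution form a profile, and $\bar E_{kin}$ is the infimum of the kinetic energies compatible with them. We use profiles as the notion of one-dimensional subsolution. No continuity and no open mixing zone is required of them.

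Every weak solution has the profile $\bar\rho=\int\rho\,dx'$, $m=\int\rho v_n\,dx'$, where $x'\in\T^{n-1}$. Indeed $\int v_n\,dx'=0$, so $v_n$ has integral $\pm m/2$ over the section $\{\rho=\pm1\}$, whose measure is $(1\pm\bar\rho)/2$. The Cauchy-Schwarz inequality gives
\begin{equation}\label{eq:CS}
F_a(m,\bar\rho)\leq\frac12\int\mu v_n^2\,dx'.
\end{equation}
In particular admissible solutions have admissible profiles.

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $n\geq2$, $a\in[0,1)$ and $\beta\in(0,1/3)$. For every profile $(\bar\rho,m)$ there are $\beta$-regular solutions $(\rho_k,v_k)$, $k\in\N$, of \eqref{eq:euler}, \eqref{eq:data} and constants $c_k,C_k>0$ such that
\begin{enumerate}[a)]
\item $v_k\rightharpoonup0$ and $\rho_kv_k\rightharpoonup me_n$ in $L^2((0,T)\times\cD)$, and $\rho_k(t)\overset{*}{\rightharpoonup}\bar\rho(t)$ in $L^\infty(\cD)$ for every $t\in[0,T]$,
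\item $E^k_{kin}\to\bar E_{kin}$ in $L^1(0,T)$ and $E^k_{pot}\to\bar E_{pot}$ uniformly,
\item $(\rho_k,v_k)=(\rho_0,0)$ for $|x_n|\geq C_kt^2$,
\item if the profile is admissible, then $E^k_{kin}(t)+E^k_{pot}(t)\leq-c_kt^4$ for all $t\in[0,T]$.
\end{enumerate}
\end{theorem}

As an example take $h(t)=\alpha gAt^2$ with $h(T)\leq L$, and
\begin{equation}\label{eq:example}
\bar\rho=z/h,\qquad m=-\tfrac12\dot h\,(1-\bar\rho^2)\qquad\text{for }|z|<h .
\end{equation}
Then $\bar E_{kin}=h\dot h^2/6$ and $\bar E_{pot}=-gAh^2/3$, so this profile is admissible exactly for $\alpha\leq1/2$. Since $|\bar\rho|<1$ on an open set, an approximating sequence contains infinitely many different solutions. Thus Theorem \ref{thm:main} implies Theorem \ref{thm:intro}.

\subsection{Earlier results}
Admissible mixing solutions with the data \eqref{eq:data} were found in \cite{GKSz} for very large Atwood numbers and in \cite{GKBou} for the Boussinesq system. Gebhard and Kolumb\'an \cite{GKloc} then covered all Atwood numbers, and their solutions also satisfy the local energy inequality. These constructions, and the one in \cite{GHK}, rely on differential inclusions and give no continuity in the mixing zone.

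For homogeneous fluids all exponents below $1/3$ were reached by Isett \cite{Isett}, with dissipation by Buckmaster, De Lellis, Sz\'ekelyhidi and Vicol \cite{BDSV}, and in the plane by Giri and Radu \cite{GR}. H\"older solutions with a variable, continuous density are constructed in \cite{GiriKoley,MNY,Koley}. The closest result for an instability is due to Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas \cite{EPP}. They obtain admissible solutions of the homogeneous equations in three dimensions which start from a flat vortex sheet and are locally of class $\cC^\beta$ for $t>0$. That problem has no material interface.

\section{A local convex integration theorem}\label{sec:local}

Let $\cM=\T^{n-1}\times\R$. We write $\partial^k$ for any derivative of order $k$ in $(t,x)$, and $|\cdot|$ for Euclidean norms.

\begin{theorem}\label{thm:local}
Let $n\geq2$ and $\beta\in(0,1/3)$. Let $R$ be a continuous, compactly supported tensor and $v$ a bounded vector field on $\R\times\cM$. Suppose that both are smooth on $\{R\neq0\}$, and that on this set
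\begin{equation}\label{eq:hyp}
|\partial^kR|\leq C_k|R|^{1-k},\qquad|\partial^kv|\leq C_k|R|^{\frac12-k},\qquad k\geq1 .
\end{equation}
Then there are $w\in\cC^\beta(\R\times\cM)$ and $\pi\in\cC^0(\R\times\cM)$ with
\[
\partial_tw+\divv(v\odot w+w\otimes w+R)+\nabla\pi=0,\qquad\divv w=0
\]
on $\R\times\cM$, and $|w|^2+|\pi|\leq C(n,\beta)|R|$ at every point.
\end{theorem}

Localized schemes were developed by Isett and Oh \cite{IO} for $\beta<1/5$ and in \cite{EPP} for $\beta<1/3$ in a fixed spatial domain, both in three dimensions. We need moving domains, the pointwise bound and the case $n=2$. Our proof follows the Newton-Nash strategy of \cite{GR}, which builds on the temporal oscillations of Cheskidov and Luo \cite{CL}. The Newton step of \cite{GR} is nonlocal because of the pressure, and the new point is a local replacement for it, Lemma \ref{lem:newton}. The use of angular momentum and of a compactly supported antidivergence is taken from \cite{IO}. Cutting the stress according to its size is familiar from adapted short maps, see \cite{CaoSz}.

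\subsection{One stage}
Given a field $v$, a length $\ell$ and a speed $u$, we put $\tau=\ell/u$. At a point $P=(t_P,x_P)$ we define
\[
[f]_k(P)=\max_{j+|\alpha|=k}\tau^j\ell^{|\alpha|}\big|(\partial_t+v(P)\cdot\nabla)^j\nabla^\alpha f(P)\big| .
\]
The coefficient $v(P)$ is frozen, that is, it is not differentiated. Changing it by at most $Cu$ changes $[f]_k(P)$ by a factor bounded in terms of $C,n,k$.

\begin{proposition}\label{prop:stage}
There are $N\in\N$, $\theta\in(0,1)$, $\beta'\in(\beta,1/3)$ and $\Lambda>1$ with $\sigma:=\Lambda^{-\beta'}\leq1/2$, depending only on $n$ and $\beta$, with the following property. Let $u>0$, $0<\ell\leq1/4$, let $R$ be a smooth compactly supported tensor, and let $v$ be smooth on
\[
\cN=\bigcup_{P\in\supp R}\big\{|t-t_P|<\tau,\ |x-x_P-(t-t_P)v(P)|<\ell\big\}.
\]
Assume $[R]_k\leq\theta^2u^2$ for $0\leq k\leq N$, and assume on $\cN$ that
\begin{equation}\label{eq:vbound}
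[v]_k\leq u,\qquad1\leq k\leq N .
\end{equation}
Then there are smooth $w,\pi$ and a smooth tensor $R'$, compactly supported in $\cN$, with
\begin{equation}\label{eq:stage}
\partial_tw+\divv(v\odot w+w\otimes w+R)+\nabla\pi=\divv R',\qquad\divv w=0 .
\end{equation}
If $[\cdot]_k'$ refers to $v+w$, $\ell'=\ell/\Lambda$ and $u'=\sigma u$, then
\begin{equation}\label{eq:stagebounds}
[w]_k'\leq\tfrac12u',\qquad[R']_k'\leq\tfrac12(\theta u')^2\quad(0\leq k\leq N),\qquad|\pi|\leq u^2 .
\end{equation}
Moreover $[v+w]_k'\leq u'$ for $1\leq k\leq N$ at every point, in $\cN$ or not, near which $v$ is smooth and at which \eqref{eq:vbound} holds.
\end{proposition}

\subsection{The iteration}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Set $u_q=\sigma^qu_0$, $\ell_q=\Lambda^{-q}\ell_0$, $\tau_q=\ell_q/u_q$ and $d_q=\theta^2u_q^2/2$, where $u_0$ is chosen with $d_1\geq\sup|R|$. Let $\sK_q=\{|R|\geq d_q\}$. Take a smooth monotone function $\phi$ equal to $1$ on $[0,\sigma^2]$ and to $0$ on $[1,\infty)$, and put
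\[
S_q=\big(\phi(|R|/d_q)-\phi(|R|/d_{q+1})\big)R .
\]
Then $R=\sum_{q\geq0}S_q$, $|S_q|\leq d_q$ and $\supp S_q\subset\sK_{q+2}$. By \eqref{eq:hyp} the tensor $R$ is Lipschitz, $|\partial^kS_q|\leq Cd_q^{1-k}$, and $|\partial^kv|\leq Cu_qd_q^{-k}$ on $\sK_{q+3}$ for $1\leq k\leq N$. Furthermore
\[
\ell_q\leq u_0\tau_q,\qquad\tau_q/d_q=C\ell_0\Lambda^{-q(1-3\beta')}\leq C\ell_0 ,
\]
with constants independent of $q$ and $\ell_0$. We may therefore fix $\ell_0$ so small that the following holds for all $q$, at the scales $\ell_q,u_q$, and for any frozen velocities bounded by $\sup|v|+u_0$:
\begin{itemize}
\item $[S_q]_k\leq d_q$ for $0\leq k\leq N$,
\item $[v]_k\leq u_q$ on $\sK_{q+3}$ for $1\leq k\leq N$,
\item the neighbourhood $\cN$ of any subset of $\sK_{q+2}$ lies in $\sK_{q+3}$.
\end{itemize}

We construct $v_q=v+w_1+\dots+w_q$ and $R_q$, starting from $v_0=v$, $R_0=0$. The induction hypothesis is that $v_q-v$ and $R_q$ are smooth and supported in $\sK_{q+2}$, and that with respect to $(v_q,\ell_q,u_q)$ we have $[R_q]_k\leq d_q$ for $k\leq N$ and \eqref{eq:vbound} on $\sK_{q+3}$. Proposition \ref{prop:stage} applies to $v_q$ and $R_q+S_q$. It yields $w_{q+1},\pi_{q+1},R_{q+1}$ supported in $\sK_{q+3}$. The required bound for $v_{q+1}$ follows on $\sK_{q+3}$ from the last assertion of the proposition. On $\sK_{q+4}\setminus\sK_{q+3}$ it holds because $v_{q+1}=v$ there. This closes the induction.

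The series $w=\sum w_q$ and $\pi=\sum\pi_q$ converge uniformly and $R_q\to0$. Summing \eqref{eq:stage} gives the equation. From $|w_q|\leq u_q$ and $|\partial w_q|\leq Cu_q/\ell_q$ we get $\|w_q\|_{\cC^\beta}\leq C\Lambda^{-q(\beta'-\beta)}$, so $w\in\cC^\beta$. Finally, $w_{q+1}$ and $\pi_{q+1}$ vanish unless $u_q^2\leq2\theta^{-2}\sigma^{-6}|R|$. The pointwise bound follows by summing two geometric series.
\end{proof}

\section{A local Newton-Nash stage}\label{sec:stage}

This section proves Proposition \ref{prop:stage}. Fix $N\geq2n+2$ so large that
$\beta':=\frac{N-2}{3N+2n+6}>\beta$. For a large number $\kappa$ let
\begin{equation}\label{eq:parameters}
\theta=\kappa^{-N/2},\qquad K=\kappa^{n+1},\qquad\lambda=K\theta^{-3},\qquad\Lambda=\kappa^2\lambda .
\end{equation}
Then $\sigma=\kappa\theta$ and $K\theta\leq1$. Implicit constants may depend on $n$, $N$ and the number of derivatives taken, but never on $\kappa$ or on the data. The number $\kappa$ is fixed last.

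\subsection{Charts and smoothing}
We measure length in units of $\kappa^{-2}\ell$ and time in units of $\kappa^{-2}\tau$, so that $u=1$. Write $|f|_k$ for the seminorm $[f]_k$ with unit length and unit speed. The assumptions and the new scales become
\[
|v|_k\leq\kappa^{-2k},\quad|R|_k\leq\theta^2\kappa^{-2k},\qquad\ell'=\lambda^{-1},\quad u'=\sigma,\quad\tau'=(\lambda\sigma)^{-1}.
\]
The \emph{chart} of a point $P$ is the map $(t,y)\mapsto(t_P+t,x_P+y+tv(P))$. Let $B_\varrho(P)$ be the image of the ball of radius $\varrho$ in $\R^{1+n}$, and let
\[
\cO_\varrho=\bigcup_{P\in\supp R}B_\varrho(P),\qquad\cO=\cO_{\kappa^{3/2}} .
\]
Note that $\cO_{\kappa^2}\subset\cN$. In the chart of $P$ we have $|\partial v|\lesssim\kappa^{-2}(1+|v-v(P)|)$ on $\cN$. Gronwall's lemma, used first for $P\in\supp R$ and then for $P\in\cO$, gives
\begin{equation}\label{eq:slow}
|v-v(P)|\lesssim\varrho\kappa^{-2}\quad\text{on }B_\varrho(P),\qquad P\in\cO,\ \varrho\lesssim\kappa^{3/2}.
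\end{equation}
So if two such balls meet, their charts differ by a translation and a shear of size at most $C\kappa^{-1/2}$. On $B_\varrho(P)$ the quantity $|f|_k$ is comparable to the size of the ordinary derivatives of order $k$ in the chart of $P$.

We now use the standard covering for slowly varying metrics, cf. \cite[Section 1.4]{Hor}. Let $\cQ\subset\cO$ be a maximal set of points for which the balls $B_{1/5}(Q)$ are disjoint. It is finite, and the balls $B_{1/2}(Q)$ cover $\cO$. By comparing volumes, a ball of radius $\varrho\in[1,\kappa^{3/2}]$ contains at most $C(n)\varrho^n$ points of $\cQ$ from any time interval of length $10$. There are functions $\chi_Q\in\cC_c^\infty(B_1(Q))$ with $\sum\chi_Q=1$ on $\cO$ and $|\chi_Q|_k\lesssim1$ for all $k$.

Our functions will depend on an additional variable $s\in\T$, later replaced by $Kt$. We write $\langle f\rangle$ for the mean in $s$, and $\partial_s^{-1}f$ for the mean-free primitive when $\langle f\rangle=0$. The notation $f=O(e)$ means that $|\partial_s^jf|_k\lesssim e$ for \emph{all} $j,k\geq0$.

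Let $T_Q$ denote the Taylor polynomial of degree $N-1$ at $Q$. Put $\bar v=\sum\chi_QT_Qv$ and $\bar R=\sum\chi_QT_QR$. Since $\kappa^{-2N}=\theta^4$, we have on $\cO$
\begin{equation}\label{eq:moll}
|v-\bar v|_k+|R-\bar R|_k\lesssim\theta^4,\qquad0\leq k\leq N .
\end{equation}
Moreover $\bar R=O(\theta^2)$ is supported in $\cO_2$, and
\begin{equation}\label{eq:vbar}
\bar v-v(Q)=O(\varrho\kappa^{-2})\quad\text{on }B_\varrho(Q)\cap\cO,\qquad1\leq\varrho\leq\kappa^{3/2}.
\end{equation}

\subsection{Separating the waves}
Let $\xi_1,\dots,\xi_J$ be the vectors $e_i$ and $e_i\pm e_j$, $i<j$, divided by $\sqrt{2n-1}$. Then $\sum\xi_j\otimes\xi_j=\id$, and there are linear functionals $\gamma_j$ with $S=\sum\gamma_j(S)\xi_j\otimes\xi_j$ for all symmetric $S$. Fix unit vectors $\nu_j\perp\xi_j$.

To each $Q\in\cQ$ we attach two \emph{reservoirs}, given in its chart by
\[
\cR_Q^\pm=\{|t|\leq4,\ |y-y_Q^\pm|\leq r\},\qquad|y_Q^\pm\mp5e_1|\leq1 .
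\]
If $r=r(n)\leq1/10$ is small, the centres can be chosen one after another so that all reservoirs are disjoint. Indeed, at each choice only $C(n)$ earlier reservoirs are within reach, and each of them rules out a set of centres contained in a ball of radius $3r$.

Colour $\cQ$ with $C(n)$ colours so that different points of the same colour have disjoint balls $B_{10}$. For each colour and each $j\leq J$ fix a function in $\cC^\infty(\T)$ whose square has mean $1$, all these functions having disjoint supports. Let $\varphi_{Q,j}$ be the one belonging to $j$ and the colour of $Q$.

Let $\Sigma_Q^\pm\subset\T$ be the union of the sets $\supp\varphi_{Q',j}$ over all $j$ and all $Q'$ for which $\overline{B_2(Q')}$ meets $\cR_Q^\pm$. No such ball meets both reservoirs of $Q$. All these $Q'$ satisfy $Q\in B_{10}(Q')$ and so have different colours. Hence $\Sigma_Q^+\cap\Sigma_Q^-=\emptyset$. We can thus choose $\zeta_Q^\pm,\tilde\zeta_Q^\pm\in\cC^\infty(\T)$, from a finite list depending only on $n$, with
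\[
\zeta_Q^++\zeta_Q^-=1,\qquad\tilde\zeta_Q^\pm=1\text{ on }\supp\zeta_Q^\pm,\qquad\supp\tilde\zeta_Q^\pm\cap\Sigma_Q^\pm=\emptyset .
\]

Waves are indexed by $I=(Q,j)$ or $I=(Q,\pm)$. Each has a territory $G_I$ in the variables $(t,x,s)$ and an initial phase $\psi_I^0$:
\begin{align*}
G_{(Q,j)}&=\overline{B_2(Q)}\times\supp\varphi_{Q,j},&\psi^0_{(Q,j)}&=\nu_j\cdot y,\\
G_{(Q,\pm)}&=\big(\cR_Q^\pm\cap\{|y-y_Q^\pm|\geq r/2\}\big)\times\supp\tilde\zeta_Q^\pm,&\psi^0_{(Q,\pm)}&=|y-y_Q^\pm|^2 .
\end{align*}
By construction \emph{the territories are pairwise disjoint}. Also $G_I\subset B_8(Q)\times\T$ and $|\nabla\psi_I^0|\gtrsim1$ on $G_I$.

Only points $Q\in\cO_{C\kappa}$ will carry waves. For these let $\bar\psi_I$ solve $(\partial_t+\bar v\cdot\nabla)\bar\psi_I=0$ with $\bar\psi_I=\psi_I^0$ at time $t_Q$. By \eqref{eq:vbar}, $\bar\psi_I-\psi_I^0=O(\kappa^{-2})$ on $B_8(Q)$. We write $\Pi[\psi]$ for the orthogonal projection onto $(\nabla\psi)^\perp$.

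\subsection{The Newton step}

\begin{lemma}\label{lem:newton}
Let $S=O(e)$ be a tensor supported in $\cO_\varrho\times\T$, where $\varrho\lesssim\kappa$. Then there are a divergence-free field $V=O(e/\kappa)$, a function $\pi=O(\kappa^ne)$, a tensor $S'=O(e/\kappa)$, and for each $I$ at most $J$ vector fields $b=O(e^{1/2})$ with $\supp b\subset G_I$ and $b\cdot\nabla\bar\psi_I=0$, such that
\begin{equation}\label{eq:newton}
K\partial_sV+\partial_tV+\divv\Big(\bar v\odot V+S+\sum b\otimes b\Big)+\nabla\pi=\divv S' .
\end{equation}
All of them are supported in $\cO_{\varrho+C\kappa}\times\T$.
\end{lemma}

\begin{proof}
We treat each nonzero piece $S_Q=\chi_QS$ in the chart of $Q$.

\emph{Step 1: the mean in $s$.} Let $\eta_Q=\eta(|(t,y)|)$, and with a large constant $C_1$ put
\[
b_j^0=\varphi_{Q,j}\,\eta_Q\,\big(C_1e-\gamma_j(\langle S_Q\rangle)\big)^{1/2}\xi_j=O(e^{1/2}).
\]
The tensor $H=S_Q+\sum_jb_j^0\otimes b_j^0-C_1e\,\eta_Q^2\id$ is $O(e)$, is supported in $B_2(Q)\times\T$, and has $\langle H\rangle=0$.

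\emph{Step 2: the mean in $y$.} Fix $0\neq\phi\in\cC_c^\infty(r/2,r)$. Let $\phi_\pm=\phi(|y-y_Q^\pm|)$ and $\Pi_\pm=\Pi[\psi^0_{(Q,\pm)}]$. The linear map
\[
\mathcal TB=\int\phi_\pm^2\,\Pi_\pm B\,\Pi_\pm\,dy
\]
on symmetric matrices depends neither on $Q$ nor on the sign. It is invertible, because $B:\mathcal TB=\int\phi_\pm^2|\Pi_\pm B\Pi_\pm|^2\,dy>0$ for $B\neq0$. Define
\[
B(t,s)=\mathcal T^{-1}\partial_s^{-1}\int H\,dy,\qquad B^\pm=\partial_s(\zeta_Q^\pm B),
\]
and with a large constant $C_2$
\[
b^0_{\pm,j}=\tilde\zeta_Q^\pm\,\eta(t/2)\,\phi_\pm\big(C_2e-\gamma_j(B^\pm)\big)^{1/2}\Pi_\pm\xi_j=O(e^{1/2}).
\]
Then
\[
\sum_jb^0_{\pm,j}\otimes b^0_{\pm,j}=C_2e\big(\tilde\zeta_Q^\pm\eta(t/2)\big)^2\phi_\pm^2\Pi_\pm-\phi_\pm^2\Pi_\pm B^\pm\Pi_\pm .
\]
The first term only contributes a pressure, since
\[
\divv(\phi_\pm^2\Pi_\pm)=\nabla\int_{|y-y_Q^\pm|}^\infty(n-1)\phi(r')^2\,\frac{dr'}{r'} .
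\]
Let $G=H-\sum_\pm\phi_\pm^2\Pi_\pm B^\pm\Pi_\pm$. Then $\divv(S_Q+\sum b^0\otimes b^0)$ and $\divv G$ differ by the gradient of a function of size $O(e)$ supported in $B_8(Q)\times\T$. Since $B^++B^-=\partial_sB$, we have achieved
\[
\langle G\rangle=0,\qquad\int G\,dy=0 .
\]

\emph{Step 3: a truncated Leray projection.} Let $\Delta^{-1}$ be the convolution with the fundamental solution in $y\in\R^n$. As $G$ has integral zero,
\[
|\nabla^k\Delta^{-1}\divv G|\lesssim e(1+|y|)^{-n-k},
\]
and the same holds after differentiation in $t$ and $s$. Put $\Xi=\eta(|y|/\kappa)\Delta^{-1}\divv G$. The field $\Delta\Xi-\divv G$ is supported in $\{|y|\leq2\kappa\}$, and its $k$-th derivatives in $y$ are bounded by $Ce\kappa^{-n-2-k}$. It is orthogonal to all infinitesimal rigid motions, because both terms are. Lemma \ref{lem:antidiv}, rescaled by $\kappa$, writes it as $\divv Y$ with a tensor $Y=O(e\kappa^{-n-1})=O(e/K)$ supported in $\{|y|\leq C\kappa\}$.

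Since $\langle\Xi\rangle=0$, we may define
\[
Z=-K^{-1}\partial_s^{-1}\big(\nabla\Xi+\nabla\Xi^T-2(\divv\Xi)\id\big),\qquad V_Q=\divv Z .
\]
Both are $O(e/K)$. Moreover $\divv V_Q=0$ and $K\partial_sV_Q=\nabla\divv\Xi-\divv(G+Y)$. The remaining terms $\partial_tV_Q+\divv(\bar v\odot V_Q)$ take in the chart the form
\[
\divv\big(\partial_tZ+(\bar v-v(Q))\odot V_Q\big),
\]
and by \eqref{eq:vbar} the tensor in brackets is $O(e/K)$.

\emph{Step 4: summation.} We have obtained \eqref{eq:newton} for $S_Q$ and the fields $b^0$. The velocity and the error are $O(e/K)$, the pressure is $O(e)$, and everything is supported in $\{|t|\leq4,\ |y|\leq C\kappa\}$. At most $C\kappa^n$ of these sets contain a given point, and $\kappa^n/K=1/\kappa$. Summing over $Q$ gives the stated sizes. Finally we replace each $b^0$, which is supported in some $G_I$ and orthogonal to $\nabla\psi_I^0$, by $b=\Pi[\bar\psi_I]b^0$. This changes $\sum b^0\otimes b^0$ by $O(e\kappa^{-2})$, which we add to $S'$.
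\end{proof}

We apply the lemma $N$ times, first to $\bar R$ and then to the successive errors, add the results, and substitute $s=Kt$. Write $f=O_K(e)$ if, in the charts, every derivative of $f$ containing $j$ time derivatives is bounded by $CeK^j$. We obtain a divergence-free $V=O_K(\theta^2)$, a pressure with $|\pi|\lesssim\kappa^n\theta^2$, a tensor $S_*=O_K(\theta^4)$ and fields $b_{I,h}=O_K(\theta)$, $h=1,\dots,NJ$, all supported in $\cO_{C\kappa}$, with
\begin{equation}\label{eq:afternewton}
\partial_tV+\divv\Big(\bar v\odot V+\bar R+\sum_{I,h}b_{I,h}\otimes b_{I,h}\Big)+\nabla\pi=\divv S_* .
\end{equation}
The field $b_{I,h}$ is orthogonal to $\nabla\bar\psi_I$. It is supported in $\hat G_I=\{(t,x):(t,x,Kt)\in G_I\}$, and the sets $\hat G_I$ are pairwise disjoint.

\subsection{The Nash step}
Let $\hat v=\bar v+V$, and let $\psi_I$ be transported by $\hat v$ with the same initial value as $\bar\psi_I$. From $(\partial_t+\hat v\cdot\nabla)(\psi_I-\bar\psi_I)=-V\cdot\nabla\bar\psi_I$ we get $\psi_I-\bar\psi_I=O_K(\theta^2)$ on $B_8(Q)$. Here spatial derivatives are estimated by Gronwall's lemma and time derivatives by the equation. Hence
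\[
\tilde b_{I,h}:=\Pi[\psi_I]b_{I,h}=b_{I,h}+O_K(\theta^3).
\]

An \emph{$I$-packet of size $e$} is a real sum $\sum_{|h|\leq2NJ}c_he^{ih\lambda\psi_I}$ with coefficients $c_h=O_K(e)$ supported in $\hat G_I$. It is \emph{oscillatory} if $c_0=0$. Define
\[
W_I^0=\sqrt2\sum_h\tilde b_{I,h}\cos(h\lambda\psi_I),\qquad
W_I=(\nabla\divv-\Delta)\sum_h\frac{\sqrt2\,\tilde b_{I,h}\cos(h\lambda\psi_I)}{h^2\lambda^2|\nabla\psi_I|^2}.
\]
The field $W_I$ is divergence-free and, at each time, orthogonal to all affine fields. Because $\tilde b_{I,h}\cdot\nabla\psi_I=0$, the difference $W_I-W_I^0$ is an oscillatory packet of size $\theta/\lambda$.

Set $w=V+\sum_IW_I$. Different waves have disjoint supports. By \eqref{eq:afternewton} the left-hand side of the first equation in \eqref{eq:stage} therefore equals $\divv R''+\sum_If_I$, where
\begin{align*}
R''&=S_*+(R-\bar R)+(v-\bar v)\odot w+V\otimes V\\
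&\quad+\sum_{I,h}\big(\tilde b_{I,h}\otimes\tilde b_{I,h}-b_{I,h}\otimes b_{I,h}\big)+\sum_I\big(W_I\otimes W_I-W_I^0\otimes W_I^0\big),\\
f_I&=\partial_tW_I+\divv\Big(\hat v\odot W_I+W_I^0\otimes W_I^0-\sum_h\tilde b_{I,h}\otimes\tilde b_{I,h}\Big).
\end{align*}

We claim that $f_I$ is an oscillatory packet of size $K\theta$. Its linear part is
\[
(\partial_t+\hat v\cdot\nabla)W_I+W_I\cdot\nabla\hat v+W_I\divv\hat v,
\]
and the transport operator annihilates the phase. The remaining tensor is an oscillatory packet of size $\theta^2$ whose coefficients annihilate $\nabla\psi_I$. So in neither part does a factor $\lambda$ appear. By its definition $f_I$ is also orthogonal to all infinitesimal rigid motions.

For a vector $c$ the symmetric matrix
\[
M(c)=|\nabla\psi_I|^{-2}\big(c\odot\nabla\psi_I-(c\cdot\nabla\psi_I)\id\big)
\]
satisfies $M(c)\nabla\psi_I=c$. Thus for $h\neq0$
\[
c\,e^{ih\lambda\psi_I}=\divv\frac{M(c)e^{ih\lambda\psi_I}}{ih\lambda}-\frac{\divv M(c)}{ih\lambda}e^{ih\lambda\psi_I}.
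\]
Using this identity $N+2$ times we write $f_I=\divv Y_I+f_I'$. Here $Y_I$ is a tensor packet of size $K\theta/\lambda=\theta^4$, and $f_I'$ is a packet of size $\theta^4\lambda^{-N-1}$. In the chart, each derivative of a packet costs at most a factor $C\lambda$, because $\partial\psi_I=O_K(1)$ and $K\leq\lambda$. Hence $\|f_I'\|_{\cC^{N+1}}\lesssim\theta^4$. The field $f_I'$ is still orthogonal to the rigid motions. Lemma \ref{lem:antidiv} gives $f_I'=\divv Y_I'$ with $\|Y_I'\|_{\cC^N}\lesssim\theta^4$ and $\supp Y_I'\subset B_C(Q)$. These balls have bounded overlap. Now \eqref{eq:stage} holds with
\[
R'=R''+\sum_I(Y_I+Y_I'),
\]
and all supports lie in $\cO_{C\kappa}\subset\cN$.

\subsection{Estimates at the new scales}
We have $|w|\lesssim\theta$ and $\ell'\leq\tau'\leq1/K$. So $[f]_k'\lesssim e$ whenever $f=O_K(e)$ or $|f|_k\lesssim e$. The same bound holds for packets of size $e$, once we show $[\lambda\psi_I]_k'\lesssim1$ for $k\geq1$.

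For $k=1$ we have $\ell'\lambda|\nabla\psi_I|\lesssim1$ and
\[
\tau'\lambda\big|(\partial_t+(v+w)\cdot\nabla)\psi_I\big|=\sigma^{-1}\big|(v+w-\hat v)\cdot\nabla\psi_I\big|\lesssim\theta/\sigma\leq1 .
\]
For $k\geq2$ we have
\[
[\lambda\psi_I]_k'\lesssim\lambda(K\tau')^2=K\theta\kappa^{-2}\leq1 .
\]
Going through the terms of $w$ and $R'$, and using \eqref{eq:moll}, we find for $k\leq N$
\[
[w]_k'\lesssim\theta=\kappa^{-1}u',\qquad[R']_k'\lesssim\theta^4=\kappa^{-2}(\theta u')^2 .
\]
Together with $|\pi|\lesssim\kappa^{n-N}$ this gives \eqref{eq:stagebounds} for large $\kappa$.

Finally we return to the original units. At a point where \eqref{eq:vbound} holds we have, for $1\leq k\leq N$,
\[
[v]_k'\lesssim(\tau'/\tau)u=\Lambda^{2\beta'-1}u' .
\]
For large $\kappa$ this gives $[v]_k'\leq u'/2$. Proposition \ref{prop:stage} is proved.\qed

\section{Motions with a smooth interface}\label{sec:motions}

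In this section and the next one we work in the plane, with $x=(x_1,x_2)\in\T\times\R$ and $\nabla^\perp=(-\partial_2,\partial_1)$. The momentum equation is ignored for now. We say that a function has \emph{degree $j$} if
\begin{equation}\label{eq:degree}
\phi(t/2,x)=2^{-j}\phi(t,4x)\qquad\text{for all sufficiently small }t>0 .
\end{equation}

\begin{definition}\label{def:motion}
A \emph{motion} $(\rho,v)$ consists of a smooth divergence-free field $v$ on $(0,T+1]\times\T\times\R$ and a smooth family of embedded closed curves $\Gamma_t$, which wind once around the cylinder and are transported by $v$. We set $\rho=1$ above and $\rho=-1$ below $\Gamma_t$. We require that
\begin{enumerate}[(i)]
\item $\Gamma_t$ and $\supp v(t)$ lie in $\{|x_2|\leq L'\}$ for some $L'<L$,
\item $\rho$ and $v_2$ are even in $x_1$, and $v_1$ is odd,
\item $\rho$ has degree $0$ and $v$ has degree $1$.
\end{enumerate}
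\end{definition}

By (iii) a motion is trivial outside $\{|x_2|\leq Ct^2\}$, and
\begin{equation}\label{eq:vscaling}
|\partial_t^j\nabla^kv|\leq C_{j,k}\,t^{1-j-2k}.
\end{equation}
In particular $v$ is of class $\cC^{1/2}$ up to $t=0$, and \eqref{eq:data} holds. Only the vertical part $E_{ver}=\frac12\int\mu v_2^2\,dx$ of the kinetic energy will matter.

We fix $\chi\in\cC_c^\infty(1/2,2)$, equal to $1$ near $1$, with $\sum_{k\in\mathbb Z}\chi(2^kt)^2=1$. Given $t_0>0$ we put $\chi_k(t)=\chi(2^kt/t_0)$ for $k\geq0$, except that $\chi_0(t)=1$ for $t\geq t_0$. Then $\sum_{k\geq0}\chi_k^2=1$ on $(0,\infty)$. For $t\leq t_0$ we have $\chi_0(t/2)=0$ and $\chi_{k+1}(t/2)=\chi_k(t)$.

\begin{proposition}\label{prop:motions}
For every profile $(\bar\rho,m)$ there is a sequence of motions along which $\int\rho v_2\,dx_1\to m$ in $L^2((0,T)\times\R)$ and $E_{ver}\to\bar E_{kin}$ in $L^1(0,T)$. If the profile is admissible, each of these motions satisfies $E_{ver}+E_{pot}\leq-ct^4$ with some $c>0$.
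\end{proposition}

\begin{proof}
Extend the profile by $(\rho_0,0)$ for $t<0$ and by $(\bar\rho(T),0)$ for $t>T$. For $\lambda<1$ the pair $(\bar\rho,\lambda m)(t/\lambda,z/\lambda^2)$ is again a profile, with energies $\lambda^4\bar E_{kin}(t/\lambda)$ and $\lambda^4\bar E_{pot}(t/\lambda)$. Both operations preserve admissibility. Letting $\lambda\to1$ at the end, we may assume that the profile is trivial for $|z|\geq L_0$, where $L_0<L$. Fix $L_1\in(L_0,L)$ and a small $t_0>0$.

Up to time $3t_0$ the curve will be a graph $x_2=-H(t,x_1)$, with $H$ even and mean-free in $x_1$. Such a graph is transported by
\[
v=-\nabla^\perp\Big(\omega(t,x_2)\int_0^{x_1}\partial_tH\Big)
\]
if the cutoff $0\leq\omega\leq1$ equals $1$ near the range of $-H(t,\cdot)$. In this case
\begin{equation}\label{eq:graph}
E_{ver}\leq|\supp\omega(t,\cdot)|\int(\partial_tH)^2dx_1,\qquad E_{pot}=-gA\int H^2dx_1 .
\end{equation}

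\emph{Step 1: leaving the flat state.} Fix a smooth nondecreasing $h_*$ with $h_*(t)=t^2$ on $(0,1]$ and $h_*=2$ on $[3/2,\infty)$. For $t\leq2t_0$ let
\[
h(t)=\alpha t_0^2h_*(t/t_0),\qquad H=h(t)\sum_{k\geq0}\chi_k(t)\cos(2\pi4^kx_1),\qquad\omega=\eta\Big(\frac{x_2}{2h}\Big).
\]
Condition (iii) holds for $t\leq t_0$. By \eqref{eq:graph}, $E_{pot}=-gAh^2/2$ and $E_{ver}\leq Ch^3t^{-2}\leq C\alpha h^2$. We fix $\alpha$, depending only on $gA$, such that $E_{ver}\leq gAh^2/4$. Near $t=2t_0$ the fluid is at rest and $H=h_0\cos(2\pi x_1)$ with $h_0=2\alpha t_0^2$. We take $t_0$ so small that $4h_0<\min\{L_1-L_0,L-L_1\}$.

\emph{Step 2: two thin spikes.} Let $\vartheta$ increase smoothly from $0$ to $1$ inside $(2t_0,3t_0)$. On this interval let
\[
H=h_0\cos(2\pi x_1)+\vartheta(t)L_1\Big(\eta\Big(\frac{x_1}{\delta}\Big)-\eta\Big(\frac{x_1-1/2}{\delta}\Big)\Big),
\]
extended periodically, with a fixed cutoff $\omega\in\cC_c^\infty(-L,L)$. For small $\delta$ the spikes have the sign of the cosine, so $E_{pot}\leq-gAh_0^2/2$. Also $E_{ver}\leq C(t_0)\delta$. We choose $\delta\leq t_0$ so that $E_{ver}\leq gAh_0^2/4$.

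The function $H(3t_0,\cdot)$ has negative derivative on $(0,1/2)$. At time $3t_0$ the heavy fluid therefore occupies $\{|x_1|<c_1(x_2)/2\}$, where $c_1$ is the distribution function of $-H(3t_0,\cdot)$. The probability density $\nu=c_1'$ is smooth and positive for $|z|<L_1+h_0$, and it has mass at least $1-8\delta$ in $(-h_0,h_0)$. The horizontal average of $\rho(3t_0)$ is $2c_1-1=\rho_0*\nu$.

\emph{Step 3: following the profile.} Choose $\varphi\in\cC_c^\infty(-h_0,h_0)$ with $0\leq\varphi\leq\nu$ and $M:=\int\varphi\geq1-9\delta$. Choose a probability density $\varphi_0\in\cC_c^\infty(3t_0,4t_0)$. With $\Phi(t,z)=\varphi_0(t)\varphi(z)$ set
\[
\rho^\sharp=\rho_0*\nu+(\bar\rho-\rho_0)*\Phi,\qquad m^\sharp=m*\Phi .
\]
This pair solves the continuity equation. It equals $(\rho_0*\nu,0)$ for $t$ near $3t_0$ and for $|z|\geq L_1$. Moreover
\[
1\pm\rho^\sharp=(1\pm\bar\rho)*\Phi+(1\pm\rho_0)*(\nu-\varphi),
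\]
and the last term is positive for $|z|<L_1+h_0$. So $c=(1+\rho^\sharp)/2$ is smooth with values in $(0,1)$ on that set. The same formula and the Cauchy-Schwarz inequality give $F_a(m^\sharp,\rho^\sharp)\leq F_a(m,\bar\rho)*\Phi$. Using also $\int(\bar\rho-\rho_0)\,dz=0$, we see that the energies of the pair satisfy
\begin{equation}\label{eq:sharp}
E^\sharp_{kin}\leq M\,\bar E_{kin}*\varphi_0,\qquad E^\sharp_{pot}\leq M\,\bar E_{pot}*\varphi_0-gAh_0^2/2 .
\end{equation}

For $t\geq3t_0$ let $\Gamma_t$ consist of the two arcs $x_1=\pm c(t,x_2)/2$ in $\{|x_2|<L_1+h_0\}$ together with their endpoints. It agrees with $\Gamma_{3t_0}$ for $|x_2|\geq L_1$, so it is a smooth closed curve. Let $\Upsilon(x_1,c)$ be smooth, odd and $1$-periodic in $x_1$, with $\Upsilon(c/2,c)=1$, and put
\[
v=\tfrac14\nabla^\perp\big(m^\sharp(t,x_2)\,\Upsilon(x_1,c(t,x_2))\big).
\]
On $x_1=c/2$ we have $v_1-\frac12v_2\partial_2c=-\frac14\partial_2m^\sharp=\frac12\partial_tc$. Hence $v$ transports $\Gamma_t$. Also $\int\rho v_2\,dx_1=m^\sharp$.

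For the piecewise linear $\Upsilon$ with slopes $2/c$ and $-2/(1-c)$ one has exactly $\frac12\int\mu v_2^2\,dx_1=F_a(m^\sharp,\rho^\sharp)$. We mollify this function in $x_1$ and divide by its value at $c/2$. The result is smooth in $(x_1,c)$. It is close to the original in $H^1(\T)$, uniformly for $c$ in compact subsets of $(0,1)$. We can thus arrange $E_{ver}\leq E^\sharp_{kin}+gAh_0^2/4$.

\emph{Step 4: conclusion.} The three pieces form a motion, since the fluid is at rest near the junctions. If the profile is admissible, Steps 1 and 2 and \eqref{eq:sharp} give $E_{ver}+E_{pot}<0$ on $(0,T+1]$. This function is continuous and is divided by $16$ when a small $t$ is halved. So it is at most $-ct^4$.

Now let $t_0\to0$. The fluxes converge to $m$ in $L^2$, where on $(0,3t_0)$ we use \eqref{eq:CS}. On the whole time interval $E_{ver}\leq\bar E_{kin}*\varphi_0+gAh_0^2/4$, and the right-hand side tends to $\bar E_{kin}$ in $L^1$. On the other hand $\liminf\int_0^TE_{ver}\geq\int_0^T\bar E_{kin}$ by \eqref{eq:CS} and weak lower semicontinuity. Together these give convergence in $L^1(0,T)$.
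\end{proof}

\section{A Reynolds stress vanishing on the interface}\label{sec:stress}

The \emph{force} of a motion is
\[
f=\partial_t(\mu v)+\divv(\mu v\otimes v)+\rho gAe_2=\mu(\partial_tv+v\cdot\nabla v)+\rho gAe_2 .
\]
A function is called \emph{piecewise smooth} if, for $t>0$, it is smooth in $(t,x)$ up to the interface from either side. For $1/\varepsilon\in\N$ the compressed pair
\[
\rho^\varepsilon=\rho(t,x_1/\varepsilon,x_2),\qquad v^\varepsilon=(\varepsilon v_1,v_2)(t,x_1/\varepsilon,x_2)
\]
is again a motion. It has the same $E_{ver}$ and $E_{pot}$, and its force is $f^\varepsilon=(\varepsilon f_1,f_2)(t,x_1/\varepsilon,x_2)$.

\begin{proposition}\label{prop:stress}
Let $(\rho,v)$ be a motion. For each $\varepsilon$ there are a motion $(\rho^*,v^*)$ with force $f^*$, a function $p^*$ and a tensor $R$, both continuous up to $t=0$, such that
\[
f^*+\nabla p^*=\divv R .
\]
The tensor $R$ is piecewise smooth, has degree $2$ and vanishes on the interface of $\rho^*$. The functions $\rho^*-\rho_0$, $v^*$ and $R$ are supported in $\{|x_2|\leq\min(Ct^2,\tilde L)\}$, where $C$ and $\tilde L<L$ do not depend on $\varepsilon$. As $\varepsilon\to0$,
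\begin{equation}\label{eq:small}
\sup_t\Big(t^{-2}\|(\rho^*-\rho^\varepsilon)(t)\|_{L^1}+t^{-1}\|(v^*-v^\varepsilon)(t)\|_{L^\infty}+t^{-4}\|R(t)\|_{L^1}\Big)\to0 .
\end{equation}
\end{proposition}

Compression alone makes the stress small, because thin fingers can be held back by a weak friction between them. This friction, however, is a shear stress on the interface, and ideal fluids act on each other only through pressure. We therefore corrugate the interface, so that a pressure correlated with the slope exerts the same tangential force. The mechanism is related to the rugosity effect for viscous fluids \cite{CFS}.

Let \eqref{eq:degree} hold for the given motion when $t\leq t_0$, and define $\chi_k$ with this $t_0$. All objects below satisfy their scaling relation for $t\leq t_0/2$. It is therefore enough to estimate them on the compact interval $\cI=[t_0/4,T+1]$, on which only finitely many $\chi_k$ are nonzero.

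\subsection{A small stress}
Fix $L''\in(L',L)$ and $\omega_0\in\cC_c^\infty(-L,L)$ equal to $1$ near $[-L'',L'']$. Put
\[
\omega(t,x_2)=\sum_{k\geq0}\chi_k(2t)^2\,\omega_0(4^kx_2).
\]
If $2t\in\supp\chi_k$, the given motion is trivial outside $\{|x_2|\leq4^{-k}L'\}$. All motions below will be trivial outside $\{|x_2|\leq4^{-k}L''\}$. So for $t\in\cI$ the curl of their forces vanishes in a fixed neighbourhood of $\{\omega\neq1\}$.

Let $f$ be such a force. Then $\curl f=\partial_1f_2-\partial_2f_1$ is odd in $x_1$ and has horizontal mean zero. On functions with horizontal mean zero, $\partial_1$ is invertible, and so is $\Delta$ if we require decay in $x_2$. Define
\begin{gather*}
\psi=\Delta^{-2}\curl f,\qquad\Xi=\nabla^\perp(\omega\psi),\qquad e=\Delta^2(\omega\psi)-\curl f,\\
\cS f=\nabla\Xi+\nabla\Xi^T-\begin{pmatrix}0&\partial_1^{-2}e\\ \partial_1^{-2}e&\partial_1^{-3}\partial_2e\end{pmatrix}.
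\end{gather*}

\begin{lemma}\label{lem:S}
The tensor $\cS f$ is continuous, piecewise smooth, of degree $2$ and supported in $\supp\omega$. Its diagonal entries are even in $x_1$ and the others are odd. There is a function $p$, continuous up to $t=0$, with $f+\nabla p=\divv\cS f$.

Let $f^j$ be forces or differences of forces. Suppose that, uniformly in $t\in\cI$, the fields $f^j(t)$ are bounded in $L^3(\T\times(-L,L))$ and $\curl f^j(t)\to0$ as distributions. Then $\cS f^j\to0$ uniformly on $\cI\times\T\times\R$.
\end{lemma}

\begin{proof}
Elliptic estimates bound $\psi$ in $W^{3,3}$ by the $L^3$ norm of $f$, and $W^{3,3}$ embeds compactly into $\cC^2_{loc}$. The function $e$ is supported in $\supp\partial_2\omega$, near which $\psi$ is biharmonic, so interior estimates control all its derivatives. This proves the last assertion. It also proves continuity, because $t\mapsto f(t)$ is continuous in $L^3$. Support, parity and degree are read off from the formulas.

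A direct computation gives $\curl\divv\cS f=\Delta^2(\omega\psi)-e=\curl f$. The first component of $\divv\cS f-f$ is odd, so this field is the gradient of a periodic function $p(t)\in W^{1,3}_{loc}$. We normalize $p+gA|x_2|$ to vanish for large $x_2$. It is then continuous for $t>0$, bounded and of degree $2$. Hence it tends to zero uniformly as $t\to0$.

For piecewise smoothness write $f=f^0+\rho f^1$ with smooth $f^0,f^1$. Let $d$ be the signed distance to $\Gamma_t$. Solving recursively for the Taylor coefficients in $d$ and applying Borel's lemma, we find, locally in time, a smooth field $G$ supported near the interface such that $|G|\leq Cd^4$ and $\Delta^2G-f^1$ vanishes to infinite order at $d=0$. We may give $G$ the parity of $f$. Then $f-\Delta^2(\rho G)$ is smooth in $(t,x)$, and hence so is $\psi-\curl(\rho G)$.
\end{proof}

The forces $f^\varepsilon$ are bounded. They converge weakly, uniformly in $t\in\cI$, to $(0,\int f_2\,dx_1)$, which is curl-free. By Lemma \ref{lem:S} and scaling,
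\begin{equation}\label{eq:Seps}
\sup_t\,t^{-4}\|\cS f^\varepsilon(t)\|_{L^1}\to0\qquad\text{as }\varepsilon\to0 .
\end{equation}

\subsection{Corrugation}
We now fix $\varepsilon$. We write $(\rho,v)$, $\Gamma_t$ and $f$ for the compressed motion, its interface and its force, and $S=\cS f$. Constants may depend on $\varepsilon$. From here on $O(\cdot)$ has its ordinary meaning, uniformly for $t\in\cI$.

The reflection in $x_1$ reverses the orientation of $\Gamma_t$. So it has exactly two fixed points on the curve, one on each of the axes $x_1=0$ and $x_1=1/2$, and the curve crosses these axes at a right angle. Let $\gamma(t,s)$, $s\in\T$, be the parametrization with constant speed $l(t)$ which starts on $\{x_1=0\}$ and winds to the right. Let $\bt$ be the unit tangent, $\bn=\bt^\perp$, and let $x=\gamma+d\,\bn$ define tubular coordinates $(s,d)$. The reflection acts by $s\mapsto-s$. For $t\leq t_0$ we have $l(t/2)=l(t)$ and $4\gamma(t/2,s)=\gamma(t,4s)$.

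For small $\delta$ with $1/\delta\in\N$ let $\theta_k=2\pi4^ks/\delta$ and
\[
X=\nabla^\perp\Big(\delta^{11/4}\sum_{k\geq0}16^{-k}\chi_k(t)\sin\theta_k\;\eta(4^kd/\delta)\Big).
\]
Let $\Theta(t,\cdot)$ be the time-one map of the autonomous field $X(t,\cdot)$. It preserves area and is compatible with the reflection and with the scaling. On $\cI$, all derivatives in $(t,x)$ satisfy
\begin{equation}\label{eq:Theta}
|\partial^jX|\leq C_j\delta^{7/4-j},\qquad|\partial^j(\Theta-x-X)|\leq C_j\delta^{5/2-j}.
\end{equation}
To see the second bound, dilate $(t,x)$ by $1/\delta$. The field then has size $\delta^{3/4}$ in every $\cC^j$, and the error is quadratic in it.

With $D=\partial_t+v\cdot\nabla$ define a new motion by
\[
\rho^\delta\circ\Theta=\rho,\qquad v^\delta\circ\Theta=D\Theta .
\]
Its flow is the flow of $v$ followed by $\Theta$, so $v^\delta$ is divergence-free. Its acceleration at the point $\Theta$ is $D^2\Theta$. It agrees with $(\rho,v)$ outside the layer $\{|d|\leq2\delta\}$. Inside the layer, \eqref{eq:Theta} gives $v^\delta-v=O(\delta^{3/4})$ and $f^\delta-f=O(\delta^{-1/4})$. Hence $\|f^\delta-f\|_{L^3}=O(\delta^{1/12})$, and by Lemma \ref{lem:S}
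\begin{equation}\label{eq:Sdelta}
S^\delta:=\cS f^\delta\to S\quad\text{uniformly for }t\in\cI .
\end{equation}

The new interface $\Gamma^\delta_t$ is parametrized by $\gamma^\delta=\Theta\circ\gamma$. On $\Gamma_t$ we have
\[
X=\frac{2\pi}{l}\,\delta^{7/4}\sum_k4^{-k}\chi_k\cos\theta_k\;\bn .
\]
By \eqref{eq:Theta}, $\gamma^\delta(t,\cdot)\to\gamma(t,\cdot)$ in $\cC^1$, and the curvature of $\Gamma^\delta_t$ is
\begin{equation}\label{eq:curvature}
\varkappa=-\Big(\frac{2\pi}{l}\Big)^3\delta^{-1/4}\sum_k4^k\chi_k\cos\theta_k+O(1).
\end{equation}

\subsection{Removing the stress from the interface}

\begin{proof}[Proof of Proposition \ref{prop:stress}]
The divergence of a Hessian is a gradient. We look for a smooth function $\Phi$ such that $S^\delta+\nabla^2\Phi$ is a multiple of the identity on $\Gamma^\delta_t$, with $\nabla^2\Phi$ small in $L^1$.

From now on $\bt,\bn$ and the tubular coordinates $(s,d)$ refer to $\gamma^\delta$. Let $\phi_0,\phi_1,\phi_2$ be the values of $\Phi,\partial_d\Phi,\partial_d^2\Phi$ at $d=0$. If a prime denotes the derivative by arclength, then on the curve
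\begin{equation}\label{eq:hessian}
\nabla^2\Phi(\bt,\bn)=\phi_1'+\varkappa\phi_0',\quad\nabla^2\Phi(\bt,\bt)=\phi_0''-\varkappa\phi_1,\quad\nabla^2\Phi(\bn,\bn)=\phi_2 .
\end{equation}
Put $\varsigma^\delta=|\partial_s\gamma^\delta|\,S^\delta(\bt,\bn)$, and let $\varsigma$ be the same quantity for $\gamma$ and $S$. Both are smooth in $(t,s)$ and odd in $s$. By \eqref{eq:Sdelta}, $\varsigma^\delta\to\varsigma$ uniformly on $\cI\times\T$. The off-diagonal entry of $S^\delta+\nabla^2\Phi$ vanishes if
\begin{equation}\label{eq:phi1}
\partial_s\phi_1=-\varkappa\,\partial_s\phi_0-\varsigma^\delta .
\end{equation}

We choose
\[
\phi_0=\frac{l^3}{8\pi^4}\,\delta^{5/4}\,\varsigma\sum_k16^{-k}\chi_k\sin\theta_k
\]
and define $\phi_1$ by \eqref{eq:phi1} and $\phi_1(t,0)=0$. The functions $\phi_0$ and $\varkappa$ are even in $s$. So the right-hand side of \eqref{eq:phi1} is odd, and $\phi_1$ is periodic. By \eqref{eq:curvature},
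\[
-\varkappa\,\partial_s\phi_0=\varsigma\sum_{k,k'}2\cdot4^{k-k'}\chi_k\chi_{k'}\cos\theta_k\cos\theta_{k'}+O(\delta^{1/4}).
\]
The double sum is a trigonometric polynomial in $s/\delta$ with mean $\sum\chi_k^2=1$. An integration by parts in \eqref{eq:phi1} now shows that $\phi_1\to0$ uniformly on $\cI\times\T$ as $\delta\to0$. We use \eqref{eq:hessian} to choose $\phi_2$ so that the two diagonal entries of $S^\delta+\nabla^2\Phi$ agree.

It remains to extend these data. With $\eta_\delta(t,d)=\sum_k\chi_k^2\,\eta(4^kd/\delta)$ and $\delta'\ll\delta$ set
\[
\Phi=\phi_0\,\eta_\delta+\big(d\,\phi_1+\tfrac12d^2\phi_2\big)\eta_{\delta'} .
\]
This function has degree $6$. The curve $\Gamma_t^\delta$ is $\cC^1$-close to $\Gamma_t$ and has curvature $O(\delta^{-1/4})$, so its tubular coordinates are valid for $|d|\leq2\delta$. By \eqref{eq:Theta} they have first derivatives $O(1)$ and second derivatives $O(1/\delta)$ there. The Hessian of the first term of $\Phi$ is thus $O(\delta^{-3/4})$ on a set of area $O(\delta)$. For fixed $\delta$, the Hessian of the second term is $\phi_1\,\partial_d^2(d\,\eta_{\delta'})\,\bn\otimes\bn$ up to terms which stay bounded as $\delta'\to0$. It is supported in $\{|d|\leq2\delta'\}$. Choosing $\delta'$ small, we get
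\[
\sup_{t\in\cI}\|\nabla^2\Phi(t)\|_{L^1}\leq C\delta^{1/4}+C\sup_{\cI\times\T}|\phi_1|\to0\qquad\text{as }\delta\to0 .
\]

Let $R$ be the trace-free part of $S^\delta+\nabla^2\Phi$. It vanishes on $\Gamma^\delta_t$. With the pressure $p^\delta$ from Lemma \ref{lem:S}, put
\[
p^*=p^\delta+\tfrac12\Delta\Phi-\tfrac12\tr S^\delta,\qquad(\rho^*,v^*)=(\rho^\delta,v^\delta).
\]
Then $f^*+\nabla p^*=\divv R$. If $\delta=\delta(\varepsilon)$ is small enough, \eqref{eq:small} follows from \eqref{eq:Seps}, \eqref{eq:Sdelta} and scaling.
\end{proof}

\section{The solutions and further properties}\label{sec:further}

\subsection{Proof of Theorem \ref{thm:main}}
Take a motion from Proposition \ref{prop:motions} and apply Proposition \ref{prop:stress} to it. We regard all objects as fields on $\cM$ which depend only on $(x_1,x_n)$ and have no components in the other directions. Let $\vartheta(t)$ be a smooth cutoff, equal to $1$ for $t\leq T$ and to $0$ for $t\geq T+1/2$. Put
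\[
R_\pm=\frac{\vartheta}{1\pm a}\,R\,\mathbf 1_{\{\rho^*=\pm1\}},
\]
extended by zero to $t\leq0$. These tensors are continuous, because $R$ vanishes on the interface and $|R|\leq Ct^2$. They are smooth where they do not vanish. There, scaling and \eqref{eq:vscaling} give
\[
|\partial^kR_\pm|\leq C_kt^{2-2k},\qquad|\partial^kv^*|\leq C_kt^{1-2k}.
\]
As $t^{-2}\leq C/|R_\pm|$, condition \eqref{eq:hyp} holds. Theorem \ref{thm:local} provides $w_\pm$ and $\pi_\pm$, which vanish wherever $R_\pm$ does. Define
\[
\rho=\rho^*,\qquad v=v^*+w_++w_-,\qquad p=p^*+(1+a)\pi_++(1-a)\pi_- .
\]

The field $\rho(w_++w_-)=w_+-w_-$ is divergence-free, so the transport equation holds. On $\{w_\pm\neq0\}$ we have $\mu=1\pm a$. Multiplying the equations for $w_\pm$ by $1\pm a$ and adding them to $f^*+\nabla p^*=\divv R$ gives the momentum equation on $(0,T)$. Thus $(\rho,v)$ is a $\beta$-regular solution, and it satisfies c).

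The constant in Theorem \ref{thm:local} depends only on $n$ and $\beta$. Hence \eqref{eq:small} gives
\[
\|w_\pm(t)\|_{L^2}^2\leq C\|R(t)\|_{L^1}=o(1)\,t^4
\]
as $\varepsilon\to0$, uniformly in $t$. The horizontal kinetic energy of $v^\varepsilon$ is at most $C\varepsilon^2t^4$. By \eqref{eq:small} again, the energies $E_{kin}$ and $E_{pot}$ of the solution differ from $E_{ver}$ and $E_{pot}$ of the motion by $o(1)\,t^4$. This proves d) for small $\varepsilon$.

As $\varepsilon\to0$, the fields $v$ and $\rho v$ converge weakly in $L^2$ to $0$ and to the flux of the motion times $e_n$. A diagonal sequence therefore satisfies $v_k\rightharpoonup0$, $\rho_kv_k\rightharpoonup me_n$, and $E_{kin}^k\to\bar E_{kin}$ in $L^1$. The transport equation then gives $\rho_k(t)\overset{*}{\rightharpoonup}\bar\rho(t)$ for every $t$. Finally the functions $E^k_{pot}(t)=gA\int_0^t\int_\cD\rho_kv_k\cdot e_n$ are equicontinuous, so they converge uniformly.\qed

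\subsection{The least action principle}
For solutions and for profiles let $\cA$ be the integral over $(0,T)$ of kinetic minus potential energy. For profiles and $a=0$ this is the functional $\cA_0$ of \cite{GHK}, up to an additive constant. In that paper it is related formally to Brenier's relaxed action \cite{Brenier}. The next result identifies it in terms of regular solutions.

\begin{corollary}\label{cor:action}
Let $\beta\in(0,1/3)$. Then
\[
\min\big\{\cA(\bar\rho,m):\bar\rho(T)=-\rho_0\big\}=\lim_{\delta\to0}\,\inf\big\{\cA(\rho,v):\|\rho(T)+\rho_0\|_{L^1}\leq\delta\big\},
\]
where the minimum is taken over profiles. The infimum may be taken either over all weak solutions of \eqref{eq:euler}, \eqref{eq:data} or over the $\beta$-regular ones.
\end{corollary}

\begin{proof}
The set on the left contains a profile with $\bar\rho=\rho_0\cos(\pi t/T)$, as in \cite{GHK}. A sequence of profiles with bounded action has a weakly convergent subsequence. Along it the final densities converge weakly and $\cA$ is lower semicontinuous. This gives the existence of the minimum and, with \eqref{eq:CS}, the inequality $\leq$.

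For the converse apply Theorem \ref{thm:main} to a minimizer. The actions converge by b). The weak convergence $\rho_k(T)\rightharpoonup-\rho_0$ is strong in $L^1$, since $|\rho_k|=|\rho_0|=1$.
\end{proof}

\subsection{Larger exponents}

\begin{proposition}\label{prop:rigid}
If $\beta>1/3$, every $\beta$-regular solution satisfies $E_{kin}+E_{pot}=0$ on $[0,T]$. If $\beta>1/2$ and $a=0$, the only $\beta$-regular solution is $(\rho_0,0)$.
\end{proposition}

\begin{proof}
On either side of the interface $v$ solves the homogeneous Euler equations with a continuous pressure. For $\beta>1/3$ such solutions satisfy the local energy equality \cite{CET,DR}. Thus $\partial_te+\divv((e+p)v)=0$ off the interface, where $e=\frac12\mu|v|^2+\rho gAx_n$. All terms are continuous up to the interface from each side. By the transport equation the interface has normal speed $v\cdot\bn$. The energy flux through it is therefore $p\,v\cdot\bn$ from both sides. The flux through the walls is zero, so the total energy is constant.

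Now let $\beta>1/2$ and $a=0$. Fix $t_1\in(0,T)$ and a point of $\Gamma_{t_1}$ with normal $\bn$. The continuous field $(1,v)$ is tangent to the space-time interface. By Peano's theorem there is a trajectory $\gamma$ of $v$ through this point with $\gamma(t)\in\Gamma_t$. For $t'=t_1+\ell^{1/2}t$ put
\[
\rho_\ell(t,y)=\rho(t',\gamma(t')+\ell y),\qquad v_\ell(t,y)=\ell^{-1/2}\big(v(t',\gamma(t')+\ell y)-\dot\gamma(t')\big).
\]
Let $\phi$ be a compactly supported divergence-free test field. It has spatial integral zero, so the motion of the frame does not contribute, and for small $\ell$
\[
\iint v_\ell\cdot\partial_t\phi+v_\ell\otimes v_\ell:\nabla\phi-gA\rho_\ell\phi_n\,dy\,dt=0 .
\]
As $\ell\to0$ we have $|v_\ell|\leq C\ell^{\beta-1/2}|y|^\beta\to0$ and $\rho_\ell\to\sign(y\cdot\bn)$. Hence $\sign(y\cdot\bn)e_n$ is a gradient, which forces $\bn=\pm e_n$. So $\Gamma_t$ is horizontal, and $\rho=\rho_0$ by conservation of mass. The first part now gives $v=0$.
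\end{proof}

The profile \eqref{eq:example} with $\alpha<1/2$ loses energy. So Theorem \ref{thm:main} is false for every $\beta>1/3$.

\section{Summary and further questions}\label{sec:summary}

For $\beta<1/3$, the horizontal averages of admissible $\beta$-regular solutions and those of all admissible weak solutions have the same weak closure, namely the set of admissible profiles. Neither H\"older regularity below the Onsager exponent nor a smooth interface can therefore select a subsolution. For the same reason, a bound on the released potential energy has the same optimal constant in both classes. This applies to the bound of Kalinin, Menon and Wu \cite{KMW}, whose sharpness for bounded solutions was shown in \cite{GKloc}.

Theorem \ref{thm:main} also applies to the minimizers constructed in \cite{GHK}, with or without the dissipative potential used there. In the periodic channel they are limits of genuine two-phase flows, whether or not they have mixed resting regions.

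Several points are left open.
\begin{itemize}
\item Our solutions are admissible in the sense of \cite{GHK,GKBou,GKSz}. We do not prove that their energy is monotone, or that they satisfy the local energy inequality obtained in \cite{GKloc} for bounded solutions.
\item For $1/3\leq\beta\leq1/2$ we do not know whether a $\beta$-regular admissible solution can leave the flat state. For $a>0$ we also leave the range $\beta>1/2$ open.
\item The thin spikes of Section \ref{sec:motions} make the constants $C_k$ in Theorem \ref{thm:main} large. The theorem prescribes volume fractions and energies, but not the outer edge of the mixing zone.
\item For $n\geq3$ our interfaces depend on a single horizontal variable. Lateral walls and curved initial interfaces are not treated.
\end{itemize}

\appendix
\section{A compactly supported antidivergence}

An operator of the following kind is due to Isett and Oh \cite{IO}. We can afford to lose one derivative, and then there is a short proof.

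\begin{lemma}\label{lem:antidiv}
Let $\mathsf Q\subset\R^n$ be an open cube. Let $f\in\cC_c^\infty(\mathsf Q;\R^n)$ satisfy $\int f\,dy=0$ and $\int(y_if_j-y_jf_i)\,dy=0$ for all $i,j$. Then $f=\divv Y$ for a tensor $Y\in\cC_c^\infty(\mathsf Q)$ which depends linearly on $f$ and satisfies $\|Y\|_{\cC^k}\leq C(k,\mathsf Q)\|f\|_{\cC^{k+1}}$. The construction commutes with differentiation in parameters.
\end{lemma}

\begin{proof}
Let $\mathsf Q=\mathsf I^n$ and fix $\varphi\in\cC_c^\infty(\mathsf I)$ with integral $1$. For $h\in\cC_c^\infty(\mathsf Q)$ with integral zero put
\[
h_i=\varphi(y_1)\cdots\varphi(y_i)\int h\,dy_1\cdots dy_i,\qquad(\mathcal Bh)_i=\int_{-\infty}^{y_i}(h_{i-1}-h_i)\,dy_i' .
\]
Here $h_0=h$ and $h_n=0$. So $\mathcal Bh$ is compactly supported in $\mathsf Q$, $\divv\mathcal Bh=h$, and $\mathcal B$ is bounded on each $\cC^k$.

Let $M_{ij}=(\mathcal Bf_i)_j$. Since $\int M_{ij}=-\int y_jf_i$, the antisymmetric part $\Omega$ of $M$ has integral zero. Put $H_{ijk}=(\mathcal B\Omega_{ij})_k$, which is antisymmetric in $i,j$, and
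\[
Y_{ij}=\tfrac12(M_{ij}+M_{ji})+\sum_k\partial_k(H_{ikj}+H_{jki}).
\]
We have $\sum_{j,k}\partial_j\partial_kH_{ikj}=\sum_k\partial_k\Omega_{ik}$ and $\sum_{j,k}\partial_j\partial_kH_{jki}=0$. Hence $\divv Y=f$.
\end{proof}

\end{document}
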